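# Binary sequences with peak sidelobe level $o(\sqrt n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n\ge2$ there is a $\pm1$ sequence of length $n$ whose nontrivial aperiodic autocorrelations are all $O(\sqrt n/(\log n)^c)$, where $c>0$ is absolute. The best previous bound had order $\sqrt{n\log n}$, and even $O(\sqrt n)$ was an open conjecture. We also show that there are $K$ binary sequences whose nontrivial autocorrelations and crosscorrelations are all $O(\sqrt{n\log 2K})$. For fixed $K\ge2$ this has the order of the Welch bound.

## 1. Introduction

For $x,x'\in\mathbb R^n$, extended by zero, put
$$C_k(x,x')=\sum_jx_{j+k}x'_j,\qquad C_k(x)=C_k(x,x).$$
The *peak sidelobe level* and *peak crosscorrelation* are
$$\mathrm{PSL}(x)=\max_{k\ne0}|C_k(x)|,\qquad \mathrm{PCC}(x,x')=\max_k|C_k(x,x')|.$$
Let $\mu(n)$ be the minimum of $\mathrm{PSL}(x)$ over binary sequences $x\in\{\pm1\}^n$. Determining its growth is a central problem of sequence design [4, 13].

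### Previous results

Katz and van der Linden [6] gave sharp bounds for Golay–Rudin–Shapiro sequences, whose PSL and PCC have order $n^{0.7302\ldots}$. Random sequences do better. After work of Moon and Moser [9] and of Alon, Litsyn and Shpunt [1], Schmidt [14] proved that their PSL is typically $(1+o(1))\sqrt{2n\log n}$. He also constructed explicit sequences with PSL at most $\sqrt{2n\log 2n}$ [15]. The best bound I know in the literature is Mercer's [8]:
$$\mu(n)\le\sqrt{2n(\log n-\log\log n+0.862)}.$$

Several authors have conjectured that some infinite family has PSL $O(\sqrt n)$; see [4, 8]. A heuristic of Ein-Dor, Kanter and Kinzel [3] predicts $\mu(n)\sim d\sqrt n$ with $d\approx0.435$. For $K$ sequences, random choice bounds all nontrivial correlations by $O(\sqrt{n\log nK})$.

In 2026 OpenAI [10, 11] proved that ultraflat $\pm1$ polynomials exist and that the merit factor $n^2/(2\sum_{k>0}C_k^2)$ is unbounded, with no stated rate. This controls the mean square of the autocorrelations. For an individual $C_k$, flatness gives only $o(n)$.

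### New results

**Theorem 1.** There is an absolute constant $c>0$ such that, for all $n\ge2$,
$$\mu(n)=O\!\left(\frac{\sqrt n}{(\log n)^c}\right).$$

This proves the $O(\sqrt n)$ conjecture at every length and shows that $\sqrt n$ is not the true order of $\mu(n)$. The same sequences have merit factor $\Omega((\log n)^{2c})$, which gives a rate in the merit factor problem. Their nontrivial periodic autocorrelations $C_k+C_{n-k}$ also obey the bound of Theorem 1.

**Theorem 2.** For all $n\ge2$ and $K\ge1$ there are $x^1,\dots,x^K\in\{\pm1\}^n$ such that every $\mathrm{PSL}(x^\alpha)$, and every $\mathrm{PCC}(x^\alpha,x^\beta)$ with $\alpha\ne\beta$, is $O(\sqrt{n\log 2K})$.

For $K\ge2$, Welch's bound [17] shows that the largest of these quantities is at least $\sqrt n/2$.

### Method

The main new ingredient is a way of rounding to signs that controls every autocorrelation. Section 2 splits the fluctuation of the autocorrelations of a random sequence into two parts. One has small entries, and the other has a uniformly small Fourier transform. Section 3 cancels the second part by a random perturbation with a prescribed Toeplitz covariance. Iteration gives Theorem 2.

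For Theorem 1 we start the iteration from a nearly binary sequence with a nearly flat spectrum. Section 4 builds one by a quantitative version of the construction in [10]. We use ideas from that paper, but none of its results.

### Notation and standard facts

Constants in $O(\cdot)$ and $\lesssim$ are absolute. Write $\mathbb T=\mathbb R/\mathbb Z$, $\mathrm e(t)=\exp(2\pi it)$, and $\hat x(\theta)=\sum_jx_j\mathrm e(j\theta)$. Let $\mathbf C(x)=(C_k(x))_{1\le k<n}$. We write $\|\cdot\|_p$ for $\ell^p$ norms and for $L^p$ norms on tori. For a random variable, $[Z]_p=(\mathbb E|Z|^p)^{1/p}$.

We use the following inequalities for $p\ge2$; see [2, 12].

* **Talagrand.** If $X$ has independent coordinates in $[-1,1]$ and $\Phi$ is convex and $1$-Lipschitz, then $[\Phi(X)-\mathbb E\Phi(X)]_p\lesssim\sqrt p$.
* **Maurey–Pisier.** If $g$ is a centred Gaussian vector with covariance $\Gamma$ and $F$ is smooth and Lipschitz, then $[F(g)-\mathbb EF(g)]_p\lesssim\sqrt p\,\big[\|\Gamma^{1/2}\nabla F(g)\|_2\big]_p$.
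* **Hoeffding and Bernstein.** A sum $S$ of $N$ independent centred variables bounded by $2$, with total variance $v$, satisfies $[S]_p\lesssim\min(\sqrt{pN},\sqrt{pv}+p)$.

The classical inequalities of Bernstein, Szegő, Jackson and M. Riesz for trigonometric polynomials are in [18].

## 2. Splitting the autocorrelations of a random sequence

Let $L\ge2$. Call a random vector $X\in[-1,1]^n$ **$L$-regular** if

* $[\Phi(X)-\mathbb E\Phi(X)]_p\le L\sqrt p$ for all $p\ge2$ and all convex $1$-Lipschitz $\Phi$, and
* $\mathbb E\|\hat X\|_{12}^{12}\le(L\sqrt n)^{12}$.

In this section $I\subseteq\{1,\dots,n-1\}$ is nonempty and $Z=(C_k(X)-\mathbb EC_k(X))_{k\in I}$.

**Lemma 3.** There is an absolute constant $D_1$ with the following property. Let $X$ be $L$-regular and let $V\subset[-1,1]^I$ satisfy $1\le|V|\le16n$. Put
$$p=D_1\log L,\qquad B=\max_{k\in I}[Z_k]_p,\qquad S=7B+\sqrt n/L.$$
Then, with probability at least $1-1/L$, we can write $Z=a+d$ with
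$$\|a\|_\infty\le S,\qquad \max_{v\in V}|\langle d,v\rangle|\le S\sqrt n/L.$$

*Proof.* The permitted sums $a+d$ form a polyhedron. Its support function is $S(\|c\|_1+L^{-1}\sqrt n\,\|c\|_V)$, where $\|\cdot\|_V$ is the gauge of $\operatorname{conv}(\pm V)$. By separation, it suffices to prove $\sup_{c\in T}\langle Z,c\rangle\le S$, where
$$T=\{c:\|c\|_1\le1\}\cap Ln^{-1/2}\operatorname{conv}(\pm V).$$

*Nets.* We use Maurey's empirical method, as in [16]. Let $m\le n$ be a power of two and put $t=n/m$. Each $c\in T$ is the mean of a random element of $\pm Ln^{-1/2}V$. By a fourth moment calculation, some average of $m$ samples lies within $O(Ln^{-1/4}m^{-1/2})$ of $c$ in $\ell^4$. There are at most $\binom{32n+m}{m}=\exp(O(m\log2t))$ possible averages.

Hence there is a map $\pi_m:T\to T$, taking at most that many values, with $\|c-\pi_mc\|_4\lesssim Ln^{-1/4}m^{-1/2}$. Since $\|v\|_2\le\|v\|_1^{1/3}\|v\|_4^{2/3}$,
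$$\|c-\pi_mc\|_2\lesssim Ln^{-1/2}t^{1/3}.\tag{1}$$
Put $\pi_{1/2}=0$. This also satisfies (1), because $\|c\|_4\le Ln^{-1/4}$. So the set $J_m=\{\pi_mc-\pi_{m/2}c:c\in T\}$ has at most $\exp(O(m\log2t))$ elements, each of Euclidean norm $O(Ln^{-1/2}t^{1/3})$.

*One level of the chain.* With $q_v(\theta)=\sum_kv_k\cos2\pi k\theta$, we have
$$\sum_kv_kC_k(x)=\int q_v|\hat x|^2.$$
Put $u=\sqrt n\,t^{1/8}$ and $H(z)=|z|^2-(|z|-u)_+^2$. The function $H$ is convex and $2u$-Lipschitz on $\mathbb C$. Splitting $q_v$ into positive and negative parts and using Parseval, we see that $x\mapsto\int q_vH(\hat x)$ is a difference of two convex $2u\|v\|_2$-Lipschitz functions. The remaining part satisfies
$$\Big|\int q_v\,(|\hat x|-u)_+^2\Big|\le\|v\|_2\,u^{-4}\|\hat x\|_{12}^6.$$
Regularity and the usual bound for a maximum of subgaussian variables now give
$$\mathbb E\max_{v\in J_m}|\langle Z,v\rangle|
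\lesssim Ln^{-1/2}t^{1/3}\Big(Lu\sqrt{m\log2t}+u^{-4}L^6n^3\Big).$$
The right side equals $\sqrt n\,(L^2t^{-1/24}\sqrt{\log 2t}+L^7t^{-1/6})$, so
$$\mathbb E\max_{v\in J_m}|\langle Z,v\rangle|\lesssim L^7\sqrt n\,t^{-1/25}.\tag{2}$$

*Stopping the chain.* Let $D_0$ be a large constant. Let $m_0$ be the largest power of two with $n/m_0\ge L^{D_0}$, and put $\pi=\pi_{m_0}$. If $n<L^{D_0}$, put $\pi=0$ instead. Summing (2) over $m\le m_0$ gives, in either case,
$$\mathbb E\sup_{c\in T}|\langle Z,\pi c\rangle|\le\frac{\sqrt n}{2L^2}.$$

The remainder $v=c-\pi c$ has $\|v\|_1\le2$ and $\|v\|_2\le L^{D_0}n^{-1/2}$. Therefore
$$\langle Z,v\rangle\le6B+L^{D_0}n^{-1/2}\Big(\sum_kZ_k^2\mathbf 1_{|Z_k|>3B}\Big)^{1/2}.$$
The last term has expectation at most $L^{D_0}3^{1-p/2}B$. This is at most $B/(2L^2)$ if $D_1$ is large. Two applications of Markov's inequality finish the proof. ∎

For a vector $d$ indexed by shifts in $\{0,\dots,n-1\}$, define
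$$P_d(\theta)=\sum_k\frac{d_k}{n-k}\,\mathrm e(k\theta),\qquad f_d=2\operatorname{Re}P_d.$$

**Proposition 4.** Let $X$ be $L$-regular and let $\sigma\ge1/L$. Suppose that
$$[Z_k]_p\lesssim\min\big(p\sigma\sqrt n,\ \sqrt{p(n-k)}\big)\qquad(k\in I,\ p\ge2).\tag{3}$$
Then, with probability at least $1-1/L$, we can write $Z=a+d$ with
$$\|a\|_\infty\lesssim\sqrt n\,\min(\sigma\log L,\sqrt{\log L}),\qquad\|P_d\|_\infty\le1/L.$$

*Proof.* For $j\ge1$ let $I_j=\{k\in I:2^{-j}n<n-k\le2^{1-j}n\}$. Apply Lemma 3 to each nonempty $I_j$, with $L_j=(2^jL)^{D_2}$ in place of $L$, where $D_2$ is a large constant. Take $V$ to consist of the real and imaginary parts of the vectors
$$\Big(\frac{2^{-j}n}{n-k}\,\mathrm e(k\theta)\Big)_{k\in I_j},\qquad\theta\in\tfrac1{8n}\mathbb Z/\mathbb Z.$$
The failure probabilities sum to at most $1/L$. By (3), the value of $S$ for $I_j$ satisfies
$$S_j\lesssim\sqrt n\,\min\big(\sigma(j+\log L),\ 2^{-j/2}\sqrt{j+\log L}\big).$$
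The second entry of the minimum is always $O(\sqrt{\log L})$. If $2^j\le L^4$, the first entry is $O(\sigma\log L)$. Otherwise the second is $O(1/L)=O(\sigma)$. This gives the bound on $a$.

By Bernstein's inequality, the supremum of a polynomial of degree less than $n$ is at most twice its maximum on our grid. So the part of $P_d$ coming from $I_j$ has supremum $O(2^j\sqrt{\log L}/L_j)$. This is at most $2^{-j}/L$ if $D_2$ is large. Sum over $j$. ∎

## 3. Cancelling the spectrally small part

Fix a sufficiently small absolute constant $\rho_0>0$. Call $y\in[-1,1]^n$ **$(\rho,A)$-good** if $\|\hat y\|_{12}\le\sqrt{n/\rho}$ and
$$\mathbf C(y)=a+d\quad\text{with}\quad\|a\|_\infty\le A,\qquad-2\le f_d\le\rho^5.$$
Since $f_d$ has mean zero, this implies
$$\|f_d\|_1\le2\rho^5,\qquad\|f_d\|_2^2\le4\rho^5.\tag{4}$$

**Proposition 5.** Let $1/n\le\rho\le\rho_0$, let $y$ be $(\rho,A)$-good, and put $\sigma^2=\rho+1-\|y\|_2^2/n$. Then some $x\in\{\pm1\}^n$ is $(\rho/4,A')$-good, where
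$$A'=A+O\Big(\sqrt n\,\min\big(\sigma\log(1/\rho),\sqrt{\log(1/\rho)}\big)\Big).$$

*Proof.* **Step 1: a covariance matrix.** Put $\gamma=40\rho$ and $\lambda=(1-\rho)^2\rho^{-2}\exp(\gamma)\le3\rho^{-2}$. Define $G(\theta)=\sum_{|k|<n}G_k\mathrm e(k\theta)$ by
$$G_0=\gamma,\qquad G_{\pm k}=-\operatorname{arsinh}\frac{\lambda d_k}{n-k}\quad(1\le k<n).$$
From $|\operatorname{arsinh}s-s|\le s^2$ and (4) we get
$$\|G-\gamma+\lambda f_d\|_\infty\le\lambda^2\|f_d\|_2^2\le36\rho.$$
Consequently
$$\rho\le G\le7\rho^{-2},\qquad\|G\|_2\le1.\tag{5}$$
The $n\times n$ matrix $\Gamma=(G_{i-j})$ satisfies $w^{\mathsf T}\Gamma w=\int G|\hat w|^2$. Its eigenvalues therefore lie in $[\rho,7\rho^{-2}]$.

**Step 2: the random sequence.** Let $g$ be a centred Gaussian vector with covariance $\Gamma$, and put
$$M_j=(1-\rho)y_j+\rho\sin g_j\in[-1,1].$$
Given $g$, let $X_1,\dots,X_n$ be independent signs with means $M_j$. We have $\mathbb E\sin g_j=0$ and $\mathbb E\sin g_i\sin g_j=\exp(-\gamma)\sinh\Gamma_{ij}$. Hence
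$$\mathbb EC_k(X)=(1-\rho)^2C_k(y)-(1-\rho)^2d_k=(1-\rho)^2a_k.\tag{6}$$
Thus $d$ is cancelled exactly in expectation. We next check the hypotheses of Proposition 4.

**Step 3: regularity.** Let $\Phi$ be convex and $1$-Lipschitz. Write $\mathbb E(\Phi(X)\mid g)=\Psi(M)$, where $\Psi$ is multilinear. By Talagrand's inequality, $[\Phi(X)-\Psi(M)]_p\lesssim\sqrt p$.

Conditionally on $g$, the covariance of $\Phi(X)$ and $X_j$ is $(1-M_j^2)\,\partial_j\Psi(M)$. Bessel's inequality gives
$$\sum_j(1-M_j^2)(\partial_j\Psi(M))^2\le\operatorname{Var}(\Phi(X)\mid g)\lesssim1.$$
By concavity, $1-M_j^2\ge\rho\cos^2g_j\ge(\partial M_j/\partial g_j)^2$. So $g\mapsto\Psi(M)$ has gradient of norm $O(1)$. The Maurey–Pisier inequality now yields
$$[\Phi(X)-\mathbb E\Phi(X)]_p\lesssim\sqrt p/\rho.$$

For fixed $\theta$, apply Hoeffding's inequality to $\hat X(\theta)-\hat M(\theta)$ and Maurey–Pisier to $\rho\sum_j\mathrm e(j\theta)\sin g_j$. Integrating over $\theta$ gives
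$$\mathbb E\|\hat X-(1-\rho)\hat y\|_{12}^{12}\lesssim n^6.$$
Thus $X$ is $L$-regular for $L=\rho^{-6}$. By Markov's inequality we also have
$$\mathbb P\big(\|\hat X\|_{12}>2\sqrt{n/\rho}\big)\lesssim\rho^6.\tag{7}$$

**Step 4: the estimate (3).** The pairs $\{j,j+k\}$ form disjoint paths, so they split into two matchings. Given $g$, the sum $C_k(X)$ therefore splits into two sums of independent signs. Their total variance is at most $2\sum_j(1-M_j^2)\le8\sigma^2n$. As $\sigma^2n\ge1$, the difference $C_k(X)-C_k(M)$ obeys the bound in (3).

It remains to treat $C_k(M)-\mathbb EC_k(M)$. The gradient of $C_k(M)$ with respect to $g$ is $\rho z$, where
$$z_j=(M_{j+k}+M_{j-k})\cos g_j.$$
Since $\|z\|_2\le2\sqrt{n-k}$ and $\rho\|\Gamma^{1/2}\|\lesssim1$, Maurey–Pisier gives the bound $O(\sqrt{p(n-k)})$.

For the other bound, put $w_j=y_{j+k}+y_{j-k}$ for $1\le j\le n$. This is a sum of two translates of restrictions of $y$ to intervals. By M. Riesz's theorem on partial sums, $\|\hat w\|_4\lesssim\|\hat y\|_4\le\sqrt{n/\rho}$. So (5) gives
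$$\rho^2w^{\mathsf T}\Gamma w\le\rho^2\|G\|_2\|\hat w\|_4^2\lesssim\rho n.\tag{8}$$
Also $|z_j-w_j|\le4\rho+2|g_j|$, and $\big[\|g\|_2\big]_p\lesssim\sqrt{p\rho n}$ by Minkowski's inequality. Hence $\big[\rho\|\Gamma^{1/2}z\|_2\big]_p\lesssim\sqrt{p\rho n}$. Maurey–Pisier gives the bound $O(p\sqrt{\rho n})$, which proves (3).

**Step 5: conclusion.** Apply Proposition 4 with $L=\rho^{-6}$, together with (6) and (7). Outside an event of probability $O(\rho^6)$, we have $\|\hat X\|_{12}\le\sqrt{4n/\rho}$ and
$$\mathbf C(X)=(1-\rho)^2a+a'+d',$$
where $\|a'\|_\infty\le A'-A$ and $\|f_{d'}\|_\infty\le2\rho^6\le(\rho/4)^5$. ∎

**Theorem 6 (rounding).** Let $1/n\le\rho\le\rho_0$. If a $(\rho,0)$-good vector $y\in[-1,1]^n$ exists, then
$$\mu(n)\lesssim\sqrt{\rho n+n-\|y\|_2^2}\;\log(1/\rho).$$

*Proof.* Apply Proposition 5 with $\rho_i=4^{-i}\rho$ for $i=0,1,\dots$, as long as $\rho_i\ge1/n$. The first step costs at most the stated bound. After it the sequence is binary, so step $i\ge1$ costs $O(\sqrt{\rho_in}\log(1/\rho_i))$. These costs sum to $O(\sqrt{\rho n}\log(1/\rho))$. When the process stops, (4) gives $|d_k|\le n\|f_d\|_1\le2n^{-4}$. ∎

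Taking $y=0$ and $\rho=\rho_0$ already gives $\mu(n)=O(\sqrt n)$.

### Proof of Theorem 2

If $K>\rho_0n$, independent uniform signs suffice, by Hoeffding's inequality and a union bound. Otherwise we run the same iteration on $K$ sequences at once. We start from $y^1=\dots=y^K=0$ and $\rho=\rho_0/K$.

We maintain two conditions. First, each $y^\alpha$ is $(\rho,A)$-good. Second, for each ordered pair $\alpha\ne\beta$,
$$(C_k(y^\alpha,y^\beta))_{0\le k<n}=a^{\alpha\beta}+d^{\alpha\beta},\qquad\|a^{\alpha\beta}\|_\infty\le A,\quad\|P_{d^{\alpha\beta}}\|_\infty\le\rho^5.$$
We omit $k=0$ when $\alpha>\beta$, so that each crosscorrelation is listed exactly once.

Give each $g^\alpha$ the covariance from Step 1, and prescribe
$$\mathbb E\,g^\alpha_{j+k}g^\beta_j=-\operatorname{arsinh}\frac{\lambda d^{\alpha\beta}_k}{n-k}.$$
Each off-diagonal block is Toeplitz, with symbol bounded by $2\lambda\rho^5+2\lambda^2\rho^{10}\le7\rho^3$. Since $7K\rho^3\le\rho$, the full matrix is positive semidefinite and has norm $O(\rho^{-2})$. Define the sequences $X^\alpha$ as in Step 2. The calculation (6) shows that every $d^{\alpha\beta}$ is also cancelled in expectation.

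For $k\ge0$, the crosscorrelation $C_k(X^\alpha,X^\beta)$ is the autocorrelation at shift $n+k$ of the concatenation $(X^\beta,X^\alpha)$, which has length $2n$. Steps 3 and 4 apply to this concatenation at these shifts. Their only use of Toeplitz structure was (8). To recover (8), split $w$ into its halves $w',w''$. Each half is a translated restriction of $y^\alpha$ or $y^\beta$ to an interval, and positive semidefiniteness gives
$$w^{\mathsf T}\Gamma w\le2w'^{\mathsf T}\Gamma^{\beta\beta}w'+2w''^{\mathsf T}\Gamma^{\alpha\alpha}w''.$$
Both terms are bounded as before.

Apply Proposition 4 to each sequence and each concatenation. The total failure probability is $O(K^2\rho^6)<1$. So both conditions can be preserved with $(\rho/4,A')$ in place of $(\rho,A)$. The first step costs $O(\sqrt{n\log2K})$, and all later steps together cost $O(\sqrt n)$. Once $\rho<1/n$, all remaining $d$-terms are $O(n^{-4})$. ∎

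## 4. A nearly binary starting sequence

**Proposition 7.** There is an absolute constant $D_3$ such that, for all sufficiently small $\varepsilon>0$ and all $n\ge\exp(\varepsilon^{-D_3})$, some $y\in[-1,1]^n$ satisfies
$$\|y\|_2^2\ge(1-O(\sqrt\varepsilon))n,\qquad\|\hat y\|_\infty\le2\sqrt n,\qquad-2\le f_{\mathbf C(y)}\le O(\sqrt\varepsilon).$$

**Proof of Theorem 1, assuming Proposition 7.** We may assume $n$ is large. Take $\varepsilon=(\log n)^{-1/D_3}$ and $\rho=\varepsilon^{1/11}$. Then $y$ is $(\rho,0)$-good and $n-\|y\|_2^2\le\rho n$. Theorem 6 gives
$$\mu(n)\lesssim\sqrt{\rho n}\,\log(1/\rho)\lesssim\sqrt n\,(\log n)^{-1/(23D_3)}.\qquad∎$$

The plan of the construction comes from [10]. One takes a nearly $\pm1$-valued polynomial with nonparallel frequencies and samples it along tuned quadratic phases. The resulting spectra are separated using random slots and a hypergraph matching. To obtain a singly exponential length, we use a new polynomial with only $\varepsilon^{-O(1)}$ terms, pack directly in a high-dimensional torus, and make the matching bound explicit.

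Call a positive quantity **polynomial** if it is at most $\varepsilon^{-O(1)}$, and **moderate** if it is at most $\exp(\varepsilon^{-O(1)})$. A product of polynomially many uniformly moderate quantities is moderate.

### 4.1 A polynomial with few frequencies

**Lemma 8.** There is a function $F(t)=\sum_{a\in\mathcal A}2\operatorname{Re}(c_a\mathrm e(a\cdot t))$ on some torus $\mathbb T^m$ such that:

* $|F|\le1$ and $2\sum_a|c_a|^2\ge1-O(\varepsilon)$;
* the vectors in $\mathcal A\subset\mathbb Z^m$ are pairwise linearly independent;
* $m$, $r=|\mathcal A|$, all $\|a\|_2$ and all $1/|c_a|$ are polynomial.

*Proof.* Let $\Delta_0$ be the triangle wave with $\Delta_0(t)=4t$ for $|t|\le1/4$ and $\Delta_0(t+1/2)=-\Delta_0(t)$. Let $s_j$ be $2^j\Delta_0$ clipped to $[-1,1]$, and put $\Delta_j=s_j-s_{j-1}$ for $j\ge1$. Then
$$\Delta_j\Delta_0\ge0,\qquad\sum_j|\Delta_j|\le1,\qquad\int|\Delta_j|=2^{-j-1}.$$
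The $k$th Fourier coefficient of $\Delta_j$ vanishes for even $k$. It is $O(2^j/k^2)$ for odd $k$, because $\Delta_j'$ has total variation $O(2^j)$.

Define
$$H(t)=\sum_{j_1+\dots+j_m\le3m}\ \prod_{i=1}^m\Delta_{j_i}(t_i).$$
Then $|H|\le1$. Also, $\int|H|$ is the probability that $m$ independent variables with law $\mathbb P(j)=2^{-j-1}$ have sum at most $3m$. Since $\mathbb E(4/3)^j=3/2$, Markov's inequality gives $\int|H|\ge1-(2/3)^m$. The Fourier coefficient of $H$ at $a$ vanishes unless every $a_i$ is odd, and in that case it has modulus at most
$$2^{O(m)}\prod_ia_i^{-2}.\tag{9}$$

Let $Q_l$ average a function over translations by $l$-torsion points, so that it keeps exactly the frequencies divisible by $l$. For even $l$ we have $Q_lH=0$. For odd $l\ge3$, the Fourier series of the triangle wave gives $|Q_l\Delta_0|\le l^{-2}$ and $Q_l|\Delta_0|\ge(1-l^{-2})/2$. Therefore
$$\sum_j|Q_l\Delta_j|\le1-Q_l|\Delta_0|+|Q_l\Delta_0|\le\tfrac23,$$
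and so $\|Q_lH\|_\infty\le(2/3)^m$. By (9) we also have $\|Q_lH\|_\infty\le2^{O(m)}l^{-2m}$. Together these give
$$\sum_{l\ge2}\|Q_lH\|_\infty\lesssim(2/3)^m.$$

By Möbius inversion, deleting all nonprimitive frequencies changes $H$ uniformly by $O((2/3)^m)$. Choose $m=O(\log(1/\varepsilon))$ so that this is at most $\varepsilon$. By (9), we can also delete all frequencies beyond a polynomial radius at a further cost of $\varepsilon$. Call the result $H'$.

Let $\Lambda$ be the sum of the moduli of the coefficients of $H'$, so $1/2\le\Lambda\le2^{O(m)}$. Then $H'(t)=\mathbb E\,\Lambda\cos(2\pi a\cdot t+\phi_a)$, where $a$ is a random frequency and we fix one representative of each pair $\pm a$. Average polynomially many independent samples. Both this average and $H'$ have polynomial Lipschitz constants. Hoeffding's inequality on a net of $\exp(O(m^2))$ points shows that some such average is uniformly within $\varepsilon$ of $H'$. Divide it by $1+3\varepsilon$ to obtain $F$.

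We have $|F|\le1$ and $\|F\|_2\ge\|F\|_1\ge1-O(\varepsilon)$. Samples with the same frequency have the same phase, so each $1/|c_a|$ is polynomial. Finally, primitive vectors that are distinct up to sign are pairwise linearly independent. ∎

Note that $r\ge2$, since a single cosine bounded by $1$ has mean square at most $1/2$.

### 4.2 Boxes with prescribed volumes

We make the curvature tuning of [10] quantitative. For each $b\in\mathcal A$ choose an integer vector $u_b\perp b$ of polynomial size with $a\cdot u_b\ne0$ for all $a\in\mathcal A\setminus\{b\}$. One can take $u_b=\|b\|_2^2z-(b\cdot z)b$, where $z\in\{1,\dots,r\}^m$ avoids $r-1$ hyperplanes. Put
$$\tau=\frac{\varepsilon}{r\max_a\|a\|_2},\qquad v_b=u_b+\frac{\tau|c_b|^2}{\prod_{b'\ne b}|b\cdot u_{b'}|}\,\frac b{\|b\|_2^2}.$$
For $a\ne b$ we have $a\cdot v_b=(1+O(\varepsilon/r))\,a\cdot u_b$. Hence
$$\prod_b|a\cdot v_b|=(1+O(\varepsilon))\,\tau|c_a|^2.$$
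All the numbers $|a\cdot v_b|^{\pm1}$ are moderate.

Put $\eta=\varepsilon/r^2$, and let $q$ be a moderate even integer to be chosen below. Rescale all the $v_b$ by a common factor so that the numbers $\lambda_{ab}=a\cdot v_b$ satisfy $\max|\lambda_{ab}|=\eta/q$. Define
$$B_a=\prod_{b\in\mathcal A}\big(-\tfrac12|\lambda_{ab}|,\tfrac12|\lambda_{ab}|\big)\subset\mathbb R^r,\qquad N=\Big(2\sum_a|B_a|\Big)^{-1}.$$
Then $N$ and all $1/|\lambda_{ab}|$ are moderate, and
$$N|B_a|=(1+O(\varepsilon))|c_a|^2.\tag{10}$$

### 4.3 Packing the boxes

Consider nonnegative weights $w_h$ on the $r$-subsets $h$, called edges, of a finite set $U$. The *load* $\ell(v)$ is the total weight of the edges containing $v$. The *codegree* of two vertices is the total weight of the edges containing both. By decreasing weights we can make every load at most $1$, losing total weight at most $\sum_v(\ell(v)-1)_+$. Call this *trimming*.

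The next lemma is a quantitative form of the Rödl nibble in Kahn's fractional setting [5].

**Lemma 9.** Suppose the total weight is $W$, all loads are at most $1$, and all codegrees are at most $\kappa$. Then there is a matching of positive-weight edges of size at least
$$(1-2\varepsilon)W-(r/\varepsilon)^{O(r)}\sqrt\kappa\,|U|.$$

*Proof.* Put $\alpha=\varepsilon/r$, $\beta=\exp(-\alpha)$, $T=\lceil\alpha^{-1}\log(1/\varepsilon)\rceil$ and $\kappa'=2\varepsilon^{-r}\kappa$. We may assume $r^2\kappa'\le1$, since otherwise the claim is trivial. Perform the following round $T$ times.

1. Give each singleton $\{v\}$ the weight $1-\ell(v)$. Mark each edge or singleton $h$ independently with probability $1-\beta^{w_h}$.
2. Add to the matching every marked edge that meets no other marked set.
3. Delete all vertices of marked sets. Multiply the weights of the surviving edges by $\beta^{1-r}$, and trim.

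Codegrees remain at most $\beta^{-rT}\kappa\le\kappa'$ throughout.

Consider a round that starts with total edge weight $W_t$. The edges and singletons meeting a given set of $s$ vertices have total weight between $s-\binom s2\kappa'$ and $s$. So the set survives with probability between $\beta^s$ and $\beta^{s-\binom s2\kappa'}$. In particular, the expected total weight before trimming is at least $\beta W_t$. An edge $h$ joins the matching with probability at least
$$(\beta^{-w_h}-1)\beta^r\ge\alpha\exp(-\varepsilon)\,w_h.$$

Condition on the survival of $v$, and let $\ell'$ be its new load before trimming. Its mean is $\ell(v)+O(r^2\kappa')$. Its second moment is at most $\ell(v)^2+O(r^2\kappa')$, because pairs of edges through $v$ that share another vertex have total product weight at most $r\kappa'$. Thus $\mathbb E(\ell'-\ell(v))^2\lesssim r^2\kappa'$, and trimming costs $O(r\sqrt{\kappa'}|U|)$ in expectation.

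It follows that $\mathbb EW_t\ge\beta^tW-O(tr\sqrt{\kappa'}|U|)$. The expected size of the matching is therefore at least
$$\alpha\exp(-\varepsilon)\sum_{t<T}\mathbb EW_t\ge\exp(-\varepsilon)(1-\varepsilon)W-O(T^2r\sqrt{\kappa'}|U|).\qquad∎$$

For an $m\times r$ matrix $\Theta$ over $\mathbb T$ and $a\in\mathcal A$, write $a\Theta\in\mathbb T^r$ for the corresponding integer combination of its rows.

**Lemma 10.** For a suitable moderate $q$, there are matrices $\Theta_1,\dots,\Theta_S$ with $(1-O(\varepsilon))N\le S\le N$ such that the $2rS$ boxes $\pm a\Theta_s+B_a$ are pairwise disjoint in $\mathbb T^r$.

*Proof.* Let $\Theta$ be uniformly random. Because the frequencies are pairwise linearly independent, the points $a\Theta$ are uniform and pairwise independent.

Divide $\mathbb T^r$ into the standard grid of cubes of side $1/q$. Since $q$ is even, the cubes fall into pairs $\{Q,-Q\}$ with $Q\ne-Q$. Let $\mathcal G$ be the set of $\Theta$ for which the points $a\Theta$ lie in distinct pairs, each at distance more than $2\eta/q$ from the boundary of its cube. Then
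$$\mathbb P(\mathcal G)\ge1-4\varepsilon-r^2q^{-r}.$$

*Random slots.* Independently for each pair $\{Q,-Q\}$, choose a type $a$ with probability $p_a=2N|B_a|$. Then choose a uniformly random translate of the grid tiling by $(1+\eta)B_a$. Each tile contained in $Q$, together with its negative, is a *vertex* of type $a$. If the tile has centre $z$, the *core* of this vertex is $\pm z+\eta B_a$. By (10), there are at most $N\varepsilon^{-O(1)}$ vertices.

Let $U_a$ be the union of the cores of type $a$, and put $\zeta=(\eta/(1+\eta))^r$. For fixed $\Theta\in\mathcal G$, the events $a\Theta\in U_a$ are independent and have probabilities $p_a\zeta$. The number $\Lambda=\prod_a(p_a\zeta)^{-1}$ is moderate and does not depend on $q$.

*Weights.* Give a set $h$ consisting of one vertex $h_a$ of each type the weight
$$w_h=N(1+\eta)^{-r}\Lambda\;\mathbb P_\Theta\big(\Theta\in\mathcal G\text{ and }a\Theta\in\operatorname{core}(h_a)\text{ for all }a\big).$$
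The expected total weight is $N(1+\eta)^{-r}\mathbb P(\mathcal G)$.

A vertex $v$ of type $a$ has a core of measure $p_a\zeta(1+\eta)^r/N$. Its load is therefore
$$\ell(v)=\mathbb E_\Theta\big(Y(\Theta)\mid a\Theta\in\operatorname{core}(v)\big),\qquad Y(\Theta)=\mathbf 1_{\mathcal G}(\Theta)\prod_{b\ne a}\frac{\mathbf 1_{U_b}(b\Theta)}{p_b\zeta}\le\Lambda.$$
Under this conditioning, each $b\Theta$ with $b\ne a$ is still uniform. Hence all codegrees are at most $2\Lambda q^{-r}$.

Now fix the random choices in the pair containing $v$, and average over the other pairs. The mean of $\ell(v)$ is at most $1$. The variables $Y(\Theta)$ and $Y(\Theta')$ are independent unless some $b\Theta$ and $b'\Theta'$, with $b,b'\ne a$, lie in the same pair. For independent conditioned samples $\Theta,\Theta'$, this has probability at most $2r^2q^{-r}$. So
$$\operatorname{Var}\ell(v)\le2r^2\Lambda^2q^{-r}.$$
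The expected loss from trimming is thus at most $N\varepsilon^{-O(1)}\Lambda q^{-r/2}$.

*The matching.* A sufficiently large moderate $q$ makes $r^2q^{-r}\le\varepsilon$, and makes both the trimming loss and the error term in Lemma 9 at most $\varepsilon N$. Some choice of slots then has a matching of $S\ge(1-O(\varepsilon))N$ edges of positive weight.

For each of these edges choose a matrix $\Theta_s$ with every $a\Theta_s$ in the corresponding core. The boxes $\pm a\Theta_s+B_a$ lie in distinct tiles, so they are disjoint. Comparing volumes gives $S\le N$. ∎

### 4.4 Proof of Proposition 7

**A quadratic sum.** Choose a smooth even function $\omega:\mathbb R\to[0,1]$, supported in $(-1/2,1/2)$ and equal to $1$ on $|t|\le(1-\eta)/2$, whose first four derivatives are $O(\eta^{-4})$. For $M\ge1$, $0<|\lambda|\le1/4$ and $|u|\le1/2$, we claim that
$$\Big|\sum_{j\in\mathbb Z}\omega(j/M)\,\mathrm e\Big(\frac{\lambda j^2}{2M}+uj\Big)\Big|=\sqrt{\frac M{|\lambda|}}\Big(\omega(u/\lambda)+O\Big(\frac{\eta^{-4}}{M|\lambda|}\Big)\Big).\tag{11}$$
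By Poisson summation, the sum equals
$$\sum_{l\in\mathbb Z}M\int\omega(t)\,\mathrm e\big(M(\lambda t^2/2+(u-l)t)\big)\,dt.$$
For $l\ne0$ the phase has derivative at least $M|l|/4$ in modulus. Two integrations by parts bound the total of these terms by $O(\eta^{-4}/M)$. By Fourier inversion and the Fresnel integral, the term $l=0$ has modulus
$$\sqrt{M/|\lambda|}\;\Big|\int\hat\omega(z)\,\mathrm e(-zu/\lambda)\,\mathrm e\big(-z^2/(2M\lambda)\big)\,dz\Big|.$$
Replace the last exponential by $1$ and use $\int z^2|\hat\omega(z)|\,dz\lesssim\eta^{-4}$. This proves (11).

**The arrays.** Let $M$ be the largest odd integer with $n_0:=SM^r\le(1-\sqrt\varepsilon)n$. By taking $D_3$ large, we can make $M$ exceed any prescribed moderate bound. In particular, $n_0\ge(1-2\sqrt\varepsilon)n$.

Number the indices $b\in\mathcal A$ as $1,\dots,r$. For $j\in\mathbb Z^r$ with $\|j\|_\infty<M/2$, define
$$Y_s(j)=F\Big(\Theta_sj+\sum_b\frac{j_b^2}{2M}v_b\Big)\prod_b\omega(j_b/M)\in[-1,1].$$
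Expanding $F$ writes $\hat Y_s(\xi)=\sum_jY_s(j)\mathrm e(\xi\cdot j)$ as a sum of $2r$ terms, one for each frequency $\pm a$. Each term is a product of $r$ sums of the form (11). Its modulus is therefore
$$|c_a|\sqrt{M^r/|B_a|}\;\big(\psi(\xi)+O(E/M)\big).$$
Here $E$ is moderate and independent of $M$. The function $\psi$, a product of rescaled translates of $\omega$, takes values in $[0,1]$ and is supported in $\mp a\Theta_s+B_a$. It equals $1$ on at least a fraction $(1-\eta)^r$ of that box, and has a moderate Lipschitz constant. By (10), the factor in front is $(1+O(\varepsilon))\sqrt{NM^r}$.

Let $\Psi$ be the sum of all $2rS$ functions $\psi^2$. Their supports are disjoint by Lemma 10, so $0\le\Psi\le1$. Take $M\ge rSE/\varepsilon$. Then, for any unimodular numbers $z_s$,
$$\Big|\sum_sz_s\hat Y_s(\xi)\Big|^2=NM^r\big(\Psi(\xi)+O(\varepsilon)\big).\tag{12}$$
Likewise, integrating $|\hat Y_s|^2$ over the set where one of its functions $\psi$ equals $1$ gives
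$$\|Y_s\|_2^2\ge(1-O(\varepsilon))M^r.\tag{13}$$

**The sequence.** Place $Y_s(j)$ at position
$$(s-1)M^r+\frac{M^r+1}2+\sum_{b=1}^rM^{b-1}j_b.$$
This fills each of the positions $1,\dots,n_0$ exactly once. Fill the remaining positions with zeros to obtain $y\in[-1,1]^n$. By (13), $\|y\|_2^2\ge(1-O(\sqrt\varepsilon))n$.

Put $P=|\hat y|^2/n$. By (12),
$$P(\theta)=\frac{n_0}n\,\Psi(\theta,M\theta,\dots,M^{r-1}\theta)+O(\varepsilon).$$
In particular $0\le P\le1+O(\varepsilon)$, so $\|\hat y\|_\infty\le2\sqrt n$.

The main term has Lipschitz constant at most a moderate multiple of $M^{r-1}$. This is at most $\varepsilon^2n$ once $M$ exceeds a moderate bound. Jackson's theorem then gives a trigonometric polynomial $P_1$ of degree at most $\varepsilon n$ with $\|P-P_1\|_\infty\lesssim\varepsilon$.

Let $\mathcal D$ multiply the $k$th Fourier coefficient by $|k|/n$. Szegő's conjugate form of Bernstein's inequality says that $\|\mathcal DR\|_\infty\le(\deg R/n)\|R\|_\infty$ for every trigonometric polynomial $R$. Hence
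$$\|\mathcal DP\|_\infty\le\|P-P_1\|_\infty+\varepsilon\|P_1\|_\infty\lesssim\varepsilon.$$
Since $\deg P\le(1-\sqrt\varepsilon)n$, it follows that $\sum_{l\ge1}\|\mathcal D^lP\|_\infty\lesssim\sqrt\varepsilon$. Comparing Fourier coefficients gives
$$f_{\mathbf C(y)}+\frac{\|y\|_2^2}n=\sum_{l\ge0}\mathcal D^lP=P+O(\sqrt\varepsilon).$$
Therefore $-2\le f_{\mathbf C(y)}\le O(\sqrt\varepsilon)$. This proves Proposition 7, and with it Theorem 1. ∎

## 5. Concluding remark

The exponent $c$ is small and has not been optimised. The true order of $\mu(n)$ remains open. Theorem 6 loses only a fixed power of $\varepsilon$, so a version of Proposition 7 valid for $n\ge\varepsilon^{-O(1)}$ would immediately give $\mu(n)=O(n^{1/2-c})$.
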